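\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}{Hypothesis}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{S^{n-1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathbf{g}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}

\title{Universality of small waves below the Strauss exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave systems $\square u=F(u)$ in all dimensions $n\ge2$, where $F$ is homogeneous of degree $p$ below the Strauss exponent and has no sign. We prove that small solutions are universal: every solution in a truncated light cone, however large, is a limit of rescaled solutions with small smooth data supported in the unit ball. As a consequence, every discretely self-similar blow-up of the equation $V''=F(V)$ occurs for small data, with the sharp order of the lifespan. This gives the subcritical blow-up part of the Strauss conjecture for nonlinearities such as $\kappa|u|^{p-1}u$, $\kappa\in\mathbb C\setminus(-\infty,0]$, on Minkowski space and in the far region of asymptotically flat space-times. The proof rests on a compactness estimate for sources concentrated near the light cone, and on a saturation argument in which the nonlinearity acts as a control.
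\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of small solutions of
\begin{equation}\label{eq:main}
\square u=F(u),\qquad (u,\partial_tu)|_{t=0}=\ep(f,g),
\end{equation}
where $\square=\partial_t^2-\Delta$ on $\R^{1+n}$, $n\ge2$, the unknown takes values in $\R^N$, and $f,g\in C_c^\infty$. The map $F\in C^1(\R^N;\R^N)$ satisfies $F(\lambda\xi)=\lambda^pF(\xi)$ for $\lambda>0$. Throughout,
\[
1<p<p_c(n),
\]
where the Strauss exponent $p_c(n)$ is the positive root of $(n-1)p^2-(n+1)p-2=0$. The equation is invariant under $u\mapsto T^au(Tt,Tx)$, and we set
\begin{equation}\label{eq:sigma}
a=\frac2{p-1},\qquad \sigma=a-\frac{n-1}2-\frac1p>0,\qquad T_\ep=\ep^{-1/\sigma}.
\end{equation}

A solution on $[0,T]$ is a function in $L^{p+1}([0,T]\times\R^n)$ which satisfies Duhamel's formula. By the Strichartz estimate such solutions exist locally in time and are unique. They include the classical and the finite energy solutions. We write $T_*$ for the lifespan.

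We shall show that, at the time scale $T_\ep$, smallness of the data puts no restriction on the dynamics. After rescaling, the small solutions are dense among all solutions.

\subsection{History and some discussion}

For $F(u)=|u|^p$, John \cite{John} found the threshold $p_c(3)=1+\sqrt2$, and Strauss \cite{Strauss} conjectured the general value. Blow-up for $p<p_c(n)$ is due to John, Glassey \cite{Glassey} and Sideris \cite{Sideris}. Global existence for $p_c(n)<p\le\frac{n+3}{n-1}$ was completed in \cite{GLS,Tataru}. For $n\geq 3$ the subcritical lifespan is in general of order $T_\ep$; see \cite{Lindblad,LS,LZ14}.

The existence theory uses only the size of $F$, and it has been carried over to black holes and general asymptotically flat space-times \cite{LMSTW,MW,Wang}; see also \cite{AMW}. In this setting Dai, Fang and Wang \cite{DFW} treat the system $\square_\g u_1=F_{p_1}(u_2)$, $\square_\g u_2=F_{p_2}(u_1)$ for $n=3$ and $p_1,p_2\ge2$. Their nonlinearities include $\pm|u|^p$ and $\pm|u|^{p-1}u$. For $p_1=p_2<p_c(3)$ they obtain $T_*\gtrsim T_\ep$, and they compare this with the blow-up results for $|u|^p$.

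The blow-up theory is much narrower. The iteration and test function methods, in flat space \cite{John,Sideris,YZ,ISW} and on curved backgrounds \cite{CG,WY,LZ22}, need a nonlinearity with a sign or a solution which stays positive. The most general result we know on asymptotically flat space-times is that of Liu and Wang \cite{LW}. It uses data spread over a region of size about $T_\ep$. It covers $|u|^p$ under a structural condition on the metric, and the focusing nonlinearity in spherical symmetry. None of these methods applies to $\square u=i|u|^{p-1}u$, or to the system of \cite{DFW} with odd nonlinearities of opposite signs. This leaves the question whether $p_c(n)$ is the threshold for the equation in general, or only an effect of positivity.

Our answer has three steps. A small wave, viewed at the scale $T_\ep$, is a thin layer on the light cone, and its nonlinear effect is that of a source carried by the cone. This kind of limit problem goes back to Lindblad \cite{Lindblad}. We then observe that a source which oscillates in the angular variable creates a new thin layer. Its nonlinear effect is a new source on the cone, whose radial profile is multiplied by $r^\gamma$, and $\gamma>0$ exactly when $p<p_c(n)$. By repeating this and using the Weierstrass theorem, we generate all sources on the cone, and so all solutions inside it.

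The last step follows the saturation method of Agrachev and Sarychev \cite{AS}; see \cite{BDP} for a recent version with power nonlinearities. Here there is no external force, and the only control is the angular profile of the outgoing wave. Our use of the word universality differs from that in \cite{Tao}, where the nonlinearity is chosen to produce given dynamics.

\subsection{Hypotheses}

Let $F_e(\xi)=\frac12(F(\xi)+F(-\xi))$ and $F_o=F-F_e$.

\begin{hyp}[No sign]\label{H1}
The values of $F$ span $\R^N$, and for each $\ell\in\R^N$ the function $\ell\cdot F_e$ either changes sign or vanishes identically.
\end{hyp}

If $F$ is odd or even, this says precisely that the range of $F$ lies in no closed half-space through the origin. It holds for every odd $F$ whose values span $\R^N$. The other two hypotheses are used only for blow-up.

\begin{hyp}[Self-similar blow-up for the ODE]\label{H2}
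There are a nonzero solution of $V''=F(V)$ on $(-\infty,0)$, a number $\lambda\in(0,1)$ and an orthogonal matrix $\mathcal R$ commuting with $F$, such that $V(\lambda t)=\lambda^{-a}\mathcal RV(t)$.
\end{hyp}

\begin{hyp}[Asymptotic flatness]\label{H3}
The space-time contains a region $\{t\ge0,\ |x|\ge R_0\}$ in which the Lorentzian metric $\g$ is smooth, and $\g-\m$ tends to zero with all its derivatives as $|x|\to\infty$, uniformly in $t$. Here $\m$ is the Minkowski metric.
\end{hyp}

We choose the sign of $\square_\g$ so that $\square_\m=\square$. Hypothesis \ref{H3} is weaker than the space-time assumption of \cite{DFW}, and holds for all Kerr metrics.

\subsection{Main results}

We start with the linear estimate. Let $E$ be convolution with the forward fundamental solution of $\square$, and put
\[
r=|x|,\quad y=t-r,\quad \tau=\sqrt{t^2-r^2},\quad \Gamma=\{r<t\},\quad\Gamma_1=\{r<t<1\}.
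\]
For $R\in\{1,\frac12,\frac14,\dots\}$ and $j\ge0$, let $\Omega_{R,j}=\{R/2\le t<R,\ 2^{-j-1}R<y\le2^{-j}R\}$.

\begin{thm}\label{T1}
Let $2<q<\frac{2(n+1)}{n-1}$, $b=(n-1)(\frac12-\frac1q)$, $0<\nu_0<b$ and $\beta_0=\frac{n+1}2+\nu_0$. Let $Y$ be the space of functions on $\Gamma_1$ with finite norm
\[
\|G\|_Y=\sup_RR^{\beta_0}\sum_{j\ge0}2^{-j}R\,\|G\|_{L^\infty(\Omega_{R,j})}.
\]
If $\eta>0$ is small enough and $w=\max(2b-\frac2q-\eta,0)$, then $G\mapsto\tau^wEG$ is a compact operator from $Y$ to $L^q(\Gamma_1)$.
\end{thm}

Bounded sequences in $Y$ may concentrate to measures on the light cone, and no angular regularity is required. This is what we need for the main theorem.

\begin{thm}[Universality]\label{T2}
Let $n\ge2$, $1<p<p_c(n)$, and assume Hypothesis \ref{H1}. Let $U\in L^{p+1}$ be any solution of $\square U=F(U)$ in a neighborhood of $\{|x|\le t\le1\}$. For every compact set $K\subset\Gamma_1$ and every $\varrho>0$, there are $f,g\in C_c^\infty(\{|x|<1\})$ such that, for all sufficiently small $\ep>0$, the solution $u_\ep$ of \eqref{eq:main} exists up to time $T_\ep-1$ and
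\[
\big\|T_\ep^a\,u_\ep(T_\ep t-1,T_\ep x)-U(t,x)\big\|_{L^{p+1}(K)}<\varrho .
\]
\end{thm}

A version with parameters, Theorem \ref{T2'}, lets us reach a singular solution exactly.

\begin{thm}[Blow-up]\label{T3}
Let $n\ge2$, $1<p<p_c(n)$, and assume Hypotheses \ref{H1} and \ref{H2}.

\emph{(i)} There are $c>0$ and a compact subset of a finite dimensional subspace of $C_c^\infty(\{|x|<1\})^2$ such that, for every small $\ep>0$, some $(f,g)$ in this set gives a solution of \eqref{eq:main} with
\[
c\,\ep^{-1/\sigma}\le T_*\le\ep^{-1/\sigma}.
\]

\emph{(ii)} Assume also Hypothesis \ref{H3}. For every small $\ep>0$ there is $R_\ep$ with the following property. If $|x_0|\ge R_\ep$, there are smooth data supported in $\{|x-x_0|<1\}$, of norm at most $C_k\ep$ in each $C^k$, for which $\square_\g u=F(u)$ has no solution in $L^{p+1}_{\rm loc}$ up to time $\ep^{-1/\sigma}$. The constants $C_k$ do not depend on $\ep$ or $x_0$.
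\end{thm}

\begin{coro}\label{C1}
For $n\ge2$ and $1<p<p_c(n)$, the conclusions of Theorem \ref{T3} hold for the complex equation
\[
\square u=\kappa|u|^{p-1}u,\qquad\kappa\in\mathbb C\setminus(-\infty,0],
\]
and, for all four choices of $\kappa_1,\kappa_2\in\{\pm1\}$, for the real system
\[
\square u=\kappa_1|v|^{p-1}v,\qquad\square v=\kappa_2|u|^{p-1}u .
\]
\end{coro}

\begin{remark}
For $\kappa\le0$ the complex equation is globally solvable by conservation of energy. So small data global existence holds if and only if $\kappa\le0$. Theorem \ref{T2} still applies when $\kappa<0$. It shows that small defocusing waves reproduce, at late times, any prescribed large defocusing wave.
\end{remark}

\begin{remark}
Universality fails above the Strauss exponent. For $n\ge3$ and $p_c(n)<p\le\frac{n+3}{n-1}$, the weighted $L^{p+1}$ bound of \cite{GLS} implies that $T^au(Tt,Tx)\to0$ in $L^{p+1}_{\rm loc}(\Gamma)$ as $T\to\infty$ for small solutions. Some condition like Hypothesis \ref{H1} is also needed. If $n=3$ and $\ell\cdot F\ge0$, then every limit in Theorem \ref{T2} satisfies $\ell\cdot U\ge0$, by Huygens' principle and the positivity of $E$.
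\end{remark}

\begin{remark}
We do not treat $p=p_c(n)$, or systems with two different powers. In Theorem \ref{T3}(ii) no local energy decay, stationarity or symmetry is assumed, but the data lie far out. We make no claim for data at a fixed location on a curved background, or for smallness in norms containing rotation fields.
\end{remark}

\section{Notations}

We write $x=r\omega$ with $\omega\in\Sp$. The symbol $A\lesssim B$ means $A\le CB$, and $\langle\cdot\rangle$ is the mean over an angle $\psi\in[0,2\pi]$. For a function $c(x)$, the measure $c\,\delta_\Gamma=c(x)\delta(t-r)$ acts by $h\mapsto\int c(x)h(|x|,x)\,dx$. A free wave is a solution of $\square h=0$.

From Section \ref{S4} on, $q=p+1$, so that $q'=q/p$. With $b$ as in Theorem \ref{T1}, the condition $p<p_c(n)$ is equivalent to $pb<1$. We put
\begin{gather*}
\vartheta=\tfrac2q-b=\tfrac{n+1}q-\tfrac{n-1}2,\qquad \nu_1=qb-1,\qquad\gamma=1-p\nu_1=q(1-pb),\\
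\beta_1=\tfrac{(n-1)p}2=\tfrac{n+1}2+\nu_1,\qquad\beta_j=\beta_1-(j-1)\gamma\quad(j\ge1).
\end{gather*}
Then $\vartheta>0$, which means $q<\frac{2(n+1)}{n-1}$. Also $\nu_1<b$, $\gamma>0$ and $\beta_2=p(\beta_1-1)-1$. We fix $\nu_0\in(\max(\nu_1,0),b)$, so that $\beta_1<\beta_0<n$ and $p\nu_0<1$. We fix $\eta<\frac2{pq}$ as in Theorem \ref{T1}, and set
\[
w'=\tfrac2q-\eta,\qquad\zeta=\frac{w'-w}{p-1}=\frac{\min(2\vartheta,w')}{p-1}.
\]
From $b<1/p$ one checks that
\begin{equation}\label{eq:zeta}
\zeta\ge w,\qquad\zeta>\frac2{pq},\qquad\zeta+\vartheta>\frac1p .
\end{equation}
Indeed, $w'-pw=2-2pb+(p-1)\eta$ if $w>0$. Both $2\vartheta$ and $w'$ exceed $\frac{2(p-1)}{pq}$. The third inequality follows from the second. We also fix an integer $M>\zeta+2$.

A \emph{past set} is an open set $D\subset\Gamma_1$ which contains the intersection of $\Gamma$ with the causal past of each of its points. For a given past set we use the norms
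\[
\|U\|_X=\|\tau^wU\|_{L^q(D)},\quad\|U\|_Z=\|\tau^\zeta U\|_{L^q(D)},\quad\|G\|_{X^\sharp}=\|\tau^{w'}G\|_{L^{q'}(D)}.
\]
Thus $L^q(D)\subset X\subset Z$ and $L^{q'}(D)\subset X^\sharp\subset L^1(D)$. Sources are extended by zero. Finally, $\cC$ is the Banach space of continuous maps $c:\{0<|x|\le1\}\to\R^N$ with $r^{\beta_0}c\to0$ as $r\to0$, normed by $\sup r^{\beta_0}|c|$.

\section{Proof of Theorem \ref{T1}}

We first outline the proof. The starting point is Tataru's scale invariant form of the weighted Strichartz estimate of \cite{GLS}.

\begin{prop}[\cite{Tataru}]
Let $2<q<\frac{2(n+1)}{n-1}$, $b=(n-1)(\frac12-\frac1q)$ and $\eta>0$. For $G$ supported in $\Gamma$,
\begin{equation}\label{eq:tataru}
\|\tau^{2b-2/q-\eta}EG\|_{L^q(\Gamma)}\lesssim\|\tau^{2/q-\eta}G\|_{L^{q'}(\Gamma)} .
\end{equation}
\end{prop}

In particular $E:X^\sharp\to X$ is bounded. We also use that, for bounded $B\subset\R^{1+n}$,
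\begin{equation}\label{eq:local}
E:L^{q'}(B)\to L^q(B)\ \text{ is compact for }\ 2\le q<\tfrac{2(n+1)}{n-1}.
\end{equation}
This follows by interpolation between the Strichartz estimate \cite{Strichartz} at the upper endpoint and the energy estimate, which gives compactness for $q=2$.

For a source of height $\delta^{-1}$ in the layer $0\le y\le\delta$, $r\approx1$, estimate \eqref{eq:tataru} loses a factor $\delta^{-\eta/2}$. The loss becomes a gain if the source has mean zero across the layer.

\begin{lemma}\label{L:atom}
If $\eta>0$ is small enough, there is $c>0$ with the following property. Let $0<\delta\le1$, let $G$ be supported in $\{\frac14\le r\le1,\ 0\le y\le\delta\}$, and suppose that $|G|\le\delta^{-1}$ and $\int G(t,x)\,dt=0$ for almost all $x$. Then
\[
\|\tau^{2b-2/q-\eta}EG\|_{L^q(\Gamma)}\lesssim\delta^c .
\]
\end{lemma}

Theorem \ref{T1} follows by writing each dyadic piece of a source as a bounded function plus a sum of such terms.

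\subsection{Proof of Lemma \ref{L:atom}}

Let $W=\tau^{2b-2/q-\eta}EG$ and $\kappa=\delta^\mu$, with $\mu\in(0,1]$ to be chosen. Since $\tau^2\lesssim\delta$ on the support of $G$, the right side of \eqref{eq:tataru} is $O(\delta^{-\eta/2})$ for $\eta<2/q$. So we may assume $\kappa\le1/8$. We cover $\Gamma$ by three regions.

\emph{The region $y\le\kappa$.} Suppose that a point $(t,x)$ of this region is in the causal future of $(t',x')\in\operatorname{supp}G$. Then $|x-x'|\le r-r'+\kappa$. This gives $r\ge1/8$ and $rr'|\omega-\omega'|^2\le2\kappa r+\kappa^2$, so $|\omega-\omega'|\lesssim\kappa^{1/2}$. Divide $\Sp$ into $O(\kappa^{-(n-1)/2})$ cells $Q$ of size $\kappa^{1/2}$. The functions $E(1_{\omega\in Q}G)$ have boundedly overlapping supports in $\{y\le\kappa\}$. Applying \eqref{eq:tataru} to each of them and summing the $q$-th powers, we get
\[
\|W\|_{L^q(y\le\kappa)}\lesssim\kappa^{\frac{n-1}2(\frac1{q'}-\frac1q)}\delta^{-\eta/2}=\kappa^b\delta^{-\eta/2}.
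\]

\emph{The region $\tau\ge\kappa^{-1}$.} Using \eqref{eq:tataru} with $\eta'=\mu\eta/4$ in place of $\eta$,
\[
\|W\|_{L^q(\tau\ge\kappa^{-1})}\lesssim\kappa^{\eta-\eta'}\delta^{-\eta'/2}\le\delta^{\mu\eta/2}.
\]

\emph{The remaining region.} Here $\kappa\le\tau\le\kappa^{-1}$ and $t\le\kappa^{-3}$. By the mean zero condition, $G=\partial_tH$, where $|H|\le1$ and $H$ is supported in the same layer. The energy estimate gives $\|EG(t)\|_{L^2}\lesssim\|H\|_{L^1_tL^2_x}\lesssim\delta^{1/2}$. Fix $q_1\in(q,\frac{2(n+1)}{n-1})$. For any small $\eta_1>0$, \eqref{eq:tataru} bounds the $L^{q_1}$ norm of $EG$ in this region by a constant times $\kappa^{-C}\delta^{-\eta_1/2}$. By H\"older's inequality, the $L^q$ norm of $W$ there is $O(\kappa^{-C_0}\delta^{c_0})$, with $c_0,C_0>0$ depending only on $n$ and $q$.

Choosing $\mu=\min(1,c_0/2C_0)$, and then $\eta\le\mu b$, makes all three bounds positive powers of $\delta$. \qed

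\subsection{Summation}

Take $\eta<b-\nu_0$ as in Lemma \ref{L:atom}, and let $\|G\|_Y\le1$. First suppose that $G$ is supported in $\frac12\le t<1$. Write $G=\sum_jG_j$, with $G_j$ supported in $\Omega_{1,j}$, $|G_j|\le2^jm_j$ and $\sum m_j\le1$. For $j\ge2$ put
\[
c_j(x)=\int G_j\,dt,\qquad e_j=2^j1_{\{0<y<2^{-j}\}} .
\]
Then $|c_j|\le m_j$, and $c_j$ is supported in $\frac14\le r\le1$. For $J\ge2$ we have
\[
G=G^J+\sum_{j>J}\Big((G_j-c_je_j)+\sum_{i=J}^{j-1}c_j(e_{i+1}-e_i)\Big),\qquad G^J=\sum_{j\le J}G_j+e_J\sum_{j>J}c_j .
\]
Lemma \ref{L:atom} applies to each term in the brackets, after division by $Cm_j$. Hence
\begin{equation}\label{eq:approx}
\|\tau^{2b-2/q-\eta}E(G-G^J)\|_{L^q(\Gamma)}\lesssim2^{-cJ},\qquad|G^J|\lesssim2^J .
\end{equation}
Taking $J=2$ and using \eqref{eq:tataru} for $G^2$, we see that $\|\tau^{2b-2/q-\eta}EG\|_{L^q(\Gamma)}\lesssim1$. Letting $J\to\infty$ and using \eqref{eq:local} and $w\ge0$, we see that the functions $\tau^wEG$ form a relatively compact set in $L^q(\Gamma_1)$.

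In general, let $G_R$ be the part of $G$ with $R/2\le t<R$. By scaling, the functions $\tau^wEG_R$ form a relatively compact set for each $R$, and
\[
\|\tau^wEG_R\|_{L^q(\Gamma_1)}\lesssim R^{1-\beta_0+2b-\frac2q-\eta+\frac{n+1}q}=R^{b-\eta-\nu_0}.
\]
The sum over $R$ converges uniformly, which proves Theorem \ref{T1}. \qed

\medskip
We record two consequences. Suppose that $G_k$ is bounded in $Y$ and converges to $G$ as a distribution on $\{t<1\}$. Then $EG_k\to EG$ as distributions, and so
\begin{equation}\label{eq:weakstrong}
EG_k\to EG|_D\quad\text{in }X .
\end{equation}
Applying this to $G_k=c(x)\,kr^{-1}1_{\{0<y<r/k\}}$, we find that
\[
\cI c:=E(c\,\delta_\Gamma)|_D
\]
defines a bounded operator $\cI:\cC\to X$.

\section{Restatement and proof of Theorem \ref{T2}}\label{S4}

\subsection{Restatement}

Fix a past set $D$ and a compact metric space $\Theta$. Fix also a measurable function $0\le\chi\le1$ on $\R^{1+n}$, equal to $1$ on $D\cap\{\tau<\tau_0\}$ for some $\tau_0>0$.

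Let $u^0$ be the free wave with data $(f,g)$ supported in $\{|x|<1\}$. With $\delta=1/T_\ep$, set
\begin{equation}\label{eq:Lambda}
\Lambda_\ep(t,x)=\delta^{-\frac{n-1}2-\frac1p}\,u^0\Big(\frac t\delta-1,\frac x\delta\Big)1_{\{t>\delta\}} .
\end{equation}
By \eqref{eq:sigma}, the rescaled solution in Theorem \ref{T2}, extended by zero to $t<\delta$, is the solution of
\begin{equation}\label{eq:rescaled}
U=\Lambda_\ep+E(\chi F(U))
\end{equation}
with $\chi=1$.

\begin{thm}\label{T2'}
Assume Hypothesis \ref{H1}. Let $D'$ be a neighborhood of $\overline D$. Let $\theta\mapsto U_\theta$ be continuous from $\Theta$ to $L^q(D')$, with $\square U_\theta=\chi F(U_\theta)$ in $D'$, and let $\varrho>0$. Then there is a continuous map $\theta\mapsto(f_\theta,g_\theta)$ into a finite dimensional subspace of $C_c^\infty(\{|x|<1\})^2$ such that, for all small $\ep$, equation \eqref{eq:rescaled} has a solution $U_{\ep,\theta}\in L^q(D)$, continuous in $\theta$, with
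\[
\sup_\theta\|U_{\ep,\theta}-U_\theta\|_Z<\varrho .
\]
Moreover, the lifespan of \eqref{eq:main} with these data is at least $cT_\ep$, uniformly in $\theta$.
\end{thm}

Theorem \ref{T2} is the case $D=\Gamma_1$, $\chi=1$, with $\Theta$ a point.

\subsection{Preparation}

We allow a part $\Lambda$ of the solution to lie only in the weaker space $Z$.

\begin{lemma}\label{L:ift}
For $(\Lambda,\Phi)\in Z\times X$, the equation
\begin{equation}\label{eq:W}
W=\Phi+E\big(\chi[F(\Lambda+W)-F(\Lambda)]\big)
\end{equation}
has at most one solution $W\in X$. The set of pairs for which it has a solution is open, and $W$ depends continuously on $(\Lambda,\Phi)$.
\end{lemma}

\begin{proof}
By \eqref{eq:tataru} and H\"older's inequality, for a matrix valued function $A$,
\[
\|E(Ah)\|_X\lesssim\|\tau^{(p-1)\zeta}A\|_{L^{q/(p-1)}}\|h\|_X .
\]
If the first factor is finite, divide $[0,1]$ into finitely many time intervals on which it is small. By causality, $I-EA$ is block triangular with invertible diagonal blocks, so it is invertible on $X$.

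Now $\tau^{(p-1)\zeta}DF(U)=DF(\tau^\zeta U)$, and $DF$ is a continuous map from $L^q$ to $L^{q/(p-1)}$. Since $X\subset Z$, the right side of \eqref{eq:W} is continuous, and continuously differentiable in $W$, with derivative $E\chi DF(\Lambda+W)$. The difference of two solutions is annihilated by an operator $I-EA$, which gives uniqueness. The rest is the implicit function theorem.
\end{proof}

The same proof works with unweighted $L^q$ norms on bounded sets, by \eqref{eq:local}.

Let $\cO$ be the set of $\Phi\in C(\Theta;X)$ for which $U=\Phi(\theta)+E(\chi F(U))$ has a solution in $X$ for every $\theta$, and call this family of solutions $S(\Phi)$. By Lemma \ref{L:ift}, $\cO$ is open and $S:\cO\to C(\Theta;X)$ is continuous.

Let $d\in C(\Theta;\cC)$. A sequence of families $\Lambda_k(\theta)$ of functions on $\Gamma_1$, with $\Lambda_k\in C(\Theta;X)$, is a \emph{layer with mean $d$} if
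\begin{itemize}
\item[(a)] $\Lambda_k\to0$ in $C(\Theta;Z)$;
\item[(b)] $F(\Lambda_k(\theta))$ is bounded in $Y$, uniformly in $k$ and $\theta$;
\item[(c)] $F(\Lambda_k(\theta_k))\to d(\theta)\delta_\Gamma$ as distributions on $\{t<1\}$ whenever $\theta_k\to\theta$.
\end{itemize}

\begin{lemma}\label{L:layer}
Let $\Lambda_k$ be a layer with mean $d$, and let $\Phi+\cI d\in\cO$. Then $\Phi+\Lambda_k\in\cO$ for large $k$, and $S(\Phi+\Lambda_k)\to S(\Phi+\cI d)$ in $C(\Theta;Z)$.
\end{lemma}

\begin{proof}
By (b), (c) and \eqref{eq:weakstrong}, $EF(\Lambda_k)\to\cI d$ in $X$, uniformly in $\theta$. By (a), $(1-\chi)F(\Lambda_k)\to0$ in $X^\sharp$, since $\tau\ge\tau_0$ where $\chi\ne1$. So $\Phi_k=\Phi+E(\chi F(\Lambda_k))$ tends to $\Phi+\cI d$ in $C(\Theta;X)$. The function $\Lambda_k+W$ equals $S(\Phi+\Lambda_k)$ exactly when $W$ solves \eqref{eq:W} for the pair $(\Lambda_k,\Phi_k)$. These pairs tend to $(0,\Phi+\cI d)$, and Lemma \ref{L:ift} applies.
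\end{proof}

\subsection{Layers produced by the data}

We use data in the class
\[
\mathcal D=\{(\Delta^Mf_1,\Delta^Mg_1):f_1,g_1\in C_c^\infty(\R^n;\R^N)\}.
\]
The corresponding free waves satisfy (see \cite[Section 6.2]{Ho97})
\begin{equation}\label{eq:free}
|u^0|\lesssim(1+t)^{-\frac{n-1}2}(1+|y|)^{-M},\qquad\lim_{r\to\infty}r^{\frac{n-1}2}u^0(r+y,r\omega)=\varphi(y,\omega).
\end{equation}
By stationary phase, the radiation field $\varphi$ is given by
\begin{equation}\label{eq:rad}
\varphi(y,\omega)=\operatorname{Re}\,c_n\int_0^\infty e^{-i\rho y}\rho^{\frac{n-1}2}\big(\hat f+i\rho^{-1}\hat g\big)(\rho\omega)\,d\rho,\qquad c_n\in\mathbb C\setminus\{0\}.
\end{equation}
An \emph{admissible family} is a continuous map from $\Theta$ to a finite dimensional space of data in $\mathcal D$ supported in $\{|x|<1\}$. Its \emph{profile} is
\[
\cc(\theta,\omega)=\int_\R F(\varphi_\theta(y,\omega))\,dy .
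\]

\begin{lemma}\label{L:data}
For an admissible family and any sequence $\ep\to0$, the functions \eqref{eq:Lambda} form a layer with mean $r^{-\beta_1}\cc$. The profiles of admissible families are dense in $C(\Theta\times\Sp;\R^N)$.
\end{lemma}

\begin{proof}
By \eqref{eq:free}, $|\Lambda_\ep|\lesssim\delta^{-1/p}t^{-(n-1)/2}(1+y/\delta)^{-M}1_{\{t>\delta\}}$. As $\tau^2\approx ty$,
\[
\|\Lambda_\ep\|_Z^q\lesssim\delta^{q(\frac\zeta2-\frac1{pq})}\int_\delta^1t^{\frac{q\zeta}2-qb}\,dt\lesssim\Big(\delta^{q(\frac\zeta2-\frac1{pq})}+\delta^{q(\zeta+\vartheta-\frac1p)}\Big)\log\frac2\delta .
\]
This tends to zero by \eqref{eq:zeta}, proving (a). With $z=y/\delta$ we have $y|F(\Lambda_\ep)|\lesssim t^{-\beta_1}z(1+z)^{-pM}$, which gives (b). Finally, $\delta^{1/p}\Lambda_\ep(r+\delta z,x)\to r^{-(n-1)/2}\varphi(z-1,\omega)$, and (c) follows by dominated convergence in $(z,x)$.

Next, the radiation fields of data in $\mathcal D$ are dense in $C(\Sp;L^p(\R;\R^N))$. To see this, note that the real functions $\varphi$ whose Fourier transform in $y$ lies in $C_c^\infty((\R\setminus0)\times\Sp)$ are dense in this space. By \eqref{eq:rad}, each of them comes from data $(\Delta^Mf_1,\Delta^Mg_1)$ with $f_1,g_1$ in the Schwartz class. Two integrations by parts in \eqref{eq:rad} bound $(1+y^2)|\varphi|$ by a Schwartz seminorm of $(f_1,g_1)$. So we may approximate $f_1,g_1$ by compactly supported functions.

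If $\ell\cdot F\ge0$, Hypothesis \ref{H1} gives $\ell\cdot F_e=0$, then $\ell\cdot F=0$, and then $\ell=0$. Thus the values of $F$ generate $\R^N$ as a convex cone. Any continuous $\cc$ is therefore a finite sum $\sum_i\cc_i(\theta,\omega)F(\xi_i)$ with continuous $\cc_i\ge0$. Take $k_i\ge0$ in $C_c(\R)$ with disjoint supports and $\int k_i^p=1$. Then
\[
\varphi_\theta=\sum_i\cc_i(\theta,\omega)^{1/p}k_i(y)\xi_i\quad\text{satisfies}\quad\int F(\varphi_\theta)\,dy=\cc .
\]
The map $\varphi\mapsto\int F(\varphi)\,dy$ is continuous on $L^p(\R)$. Using a partition of unity on $\Theta$, we approximate $\varphi_\theta$ by the radiation fields of a family in a finite dimensional subspace of $\mathcal D$. Finally, replacing $u^0$ by $\rho^{(n-1)/2+1/p}u^0(\rho t,\rho x)$ replaces $\varphi$ by $\rho^{1/p}\varphi(\rho y,\omega)$ and leaves the profile unchanged. For large $\rho$ the data are supported in the unit ball.
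\end{proof}

\subsection{Layers produced by oscillating sources}

For $e\in\Sp$ let $k_e(\omega)=1-(e\cdot\omega)^2$. This is the squared length of the gradient of $e\cdot\omega$ on the sphere.

\begin{lemma}\label{L:osc}
Let $\beta\le\beta_1$, $A\in C_c^\infty(\Sp\setminus\{\pm e\})$ and $L\ge1$. On $\Gamma_1$ set
\[
V_L=E\big(r^{-\beta}A(\omega)\cos(Le\cdot\omega)\,\delta_\Gamma\big).
\]
Then
\begin{equation}\label{eq:VL}
|V_L|\lesssim t^{1-\beta}z^{-\nu_0}(1+z)^{-M},\qquad z=L^2y/t .
\end{equation}
There is a continuous function $0<\phi_\beta(z)\lesssim z^{-\nu_0}(1+z)^{-M}$, depending only on $\beta$ and $n$, such that for fixed $r,z,\omega$, as $L\to\infty$,
\begin{equation}\label{eq:VLlim}
V_L(r+rzL^{-2},r\omega)-r^{1-\beta}A(\omega)\phi_\beta(k_e(\omega)z)\cos(Le\cdot\omega)\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\nu=\beta-\frac{n+1}2<\nu_0<1$ and $s=n-\beta=\frac{n-1}2-\nu>0$. For $t>0$ the fundamental solution is a positive multiple of $\chi_+^{(1-n)/2}(t^2-r^2)$. Here $\chi_+^m(v)=v_+^m/\Gamma(m+1)$, and $\chi_+^m*\chi_+^{m'}=\chi_+^{m+m'+1}$; see \cite[Sections 3.2, 6.2]{Ho83}. If $(t,x)\in\Gamma$ and $P=t-x\cdot\omega'$, then $(t-\rho)^2-|x-\rho\omega'|^2=\tau^2-2\rho P$, and
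\[
\int_0^\infty\chi_+^{(1-n)/2}(\tau^2-2\rho P)\,\rho^{s-1}d\rho=\frac{\Gamma(s)}{\Gamma(1-\nu)}(2P)^{-s}\tau^{-2\nu}.
\]
Hence, with a constant $C>0$,
\begin{equation}\label{eq:poisson}
V_L=C\tau^{-2\nu}\operatorname{Re}\int_{\Sp}(t-x\cdot\omega')^{-s}A(\omega')e^{iLe\cdot\omega'}d\omega' .
\end{equation}
The phase has no critical point on the support of $A$. If $y\ge r$, integration by parts gives $V_L=O(t^{1-\beta}L^{-m})$ for all $m$, which implies \eqref{eq:VL}.

Let $y\le r$, so that $t\approx r$, and write $y=rz/L^2$. Then \eqref{eq:poisson} becomes
\[
V_L=C'\tau^{-2\nu}r^{-s}\operatorname{Re}\int_0^\infty\lambda^{s-1}e^{-\lambda z/L^2}J(\lambda)\,d\lambda,\quad J(\lambda)=\int e^{-\lambda(1-\omega\cdot\omega')}A(\omega')e^{iLe\cdot\omega'}d\omega' .
\]
The derivatives of order $m$ in $\omega'$ of $e^{-\lambda(1-\omega\cdot\omega')}$ are $O((1+\lambda)^{m/2}e^{-\lambda(1-\omega\cdot\omega')/2})$. Integration by parts therefore gives, for every $m$,
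\[
|J(\lambda)|\lesssim(1+\lambda)^{-\frac{n-1}2}\Big(1+\frac{L^2}{1+\lambda}\Big)^{-m}.
\]
We have $\tau^2\approx r^2z/L^2$ and $2\nu+s=\beta-1$. The range $\lambda\le1$ contributes $O(r^{1-\beta}z^{-\nu}L^{2\nu-2m})$. For large $m$ this is at most $L^{-1}$ times the bound \eqref{eq:VL}, since $z\le L^2$. In the range $\lambda\ge1$ we put $\lambda=L^2\mu$ and get the bound
\[
r^{1-\beta}z^{-\nu}\int_0^\infty\mu^{-\nu-1}e^{-\mu z}(1+1/\mu)^{-m}d\mu\lesssim r^{1-\beta}z^{-\nu_0}(1+z)^{-M},
\]
where we used $\nu_0>\max(\nu,0)$. This proves \eqref{eq:VL}.

Rescaling normal coordinates at $\omega$ by the factor $L$, we find
\[
L^{n-1}e^{-iLe\cdot\omega}J(L^2\mu)\to A(\omega)(2\pi/\mu)^{\frac{n-1}2}e^{-k_e(\omega)/2\mu}.
\]
By dominated convergence, \eqref{eq:VLlim} holds with
\[
\phi_\beta(z)=C''z^{-\nu}\int_0^\infty\mu^{-\nu-1}e^{-\mu z-1/(2\mu)}d\mu>0 .\qedhere
\]
\end{proof}

Fix $j\ge1$, $m\in\{1,2\}$ and $\xi\in\R^N$. For real $A,B$ define
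\[
H(A,B)=\int_0^\infty\Big\langle F\big((A\phi_{\beta_1}(z)\cos\psi+B\phi_{\beta_j}(m^2z)\cos m\psi)\,\xi\big)\Big\rangle dz .
\]
Since $p\nu_0<1$, this is a $C^1$ map, homogeneous of degree $p$. We have $F(v\xi)=|v|^pF_e(\xi)+|v|^{p-1}vF_o(\xi)$ for real $v$, and $\langle|\cos\psi|^{p-1}\cos2\psi\rangle=\frac{p-1}{p+1}\langle|\cos\psi|^{p-1}\rangle>0$. Hence there are positive constants $C_1,C_2,C_3$, independent of $\xi$, such that
\begin{equation}\label{eq:H}
H(A,0)=C_1|A|^pF_e(\xi),\qquad\partial_BH(1,0)=\begin{cases}C_2F_e(\xi),&m=1,\\C_3F_o(\xi),&m=2.\end{cases}
\end{equation}

\begin{lemma}\label{L:mean}
Let $A,B_0\in C_c^\infty(\Sp\setminus\{\pm e\})$, and let $B=B_1(\theta)B_0(\omega)$ with $B_1\in C(\Theta)$. Put
\[
c_L=L^{2/p}\big(r^{-\beta_1}A\cos(Le\cdot\omega)+r^{-\beta_j}B\cos(mLe\cdot\omega)\big)\xi .
\]
As $L\to\infty$, the functions $\Lambda_L=E(c_L\delta_\Gamma)$ on $\Gamma_1$ form a layer with mean
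\begin{equation}\label{eq:mean}
d=r^{-\beta_2}k_e^{-1}H(A,Br^{\beta_1-\beta_j}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:VL}, $|\Lambda_L|\lesssim L^{2/p}t^{1-\beta_1}z^{-\nu_0}(1+z)^{-M}$ with $z=L^2y/t$. Therefore
\[
\|\Lambda_L\|_Z^q\lesssim L^{q(\frac2{pq}-\zeta)}\int_0^1t^{q(\zeta+\vartheta-\nu_1)}\frac{dt}t\int_0^\infty z^{q(\frac\zeta2-\nu_0)}(1+z)^{-qM}dz .
\]
By \eqref{eq:zeta} and $\nu_1<\nu_0<1/p$, both integrals converge and the power of $L$ is negative. This proves (a). The bound $y|F(\Lambda_L)|\lesssim t^{-\beta_2}z^{1-p\nu_0}(1+z)^{-pM}$ gives (b).

For (c), the region $y\ge r$ is negligible by the same bound. In the region $y\le r$, substitute $t=r+rz/L^2$. For a test function $h$, dominated convergence and \eqref{eq:VLlim} show that $\int F(\Lambda_L)h$ differs by $o(1)$ from
\[
\int\!\!\int_0^\infty rF\Big(\big(r^{1-\beta_1}A\phi_{\beta_1}(k_ez)\cos\psi+r^{1-\beta_j}B\phi_{\beta_j}(m^2k_ez)\cos m\psi\big)\xi\Big)h(r,x)\,dz\,dx,
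\]
evaluated at $\psi=Le\cdot\omega$. By the Riemann--Lebesgue lemma, we may replace the integrand by its mean in $\psi$ in the limit. This gives \eqref{eq:mean}, because $1+p(1-\beta_1)=-\beta_2$.
\end{proof}

\subsection{Saturation}

Let $\cM_j\subset C(\Theta;\cC)$ be the linear space of sums
\[
\sum_{i=1}^jr^{-\beta_i}\cc_i(\theta,\omega),\qquad\cc_i\in C(\Theta\times\Sp;\R^N).
\]
Let $\mathcal G$ be the closure of $S(\cO\cap\cI\cM_1)$ in $C(\Theta;Z)$. We call a set $\mathcal A\subset C(\Theta;\cC)$ \emph{attainable} if $S(\cI c)\in\mathcal G$ for all $c\in\mathcal A$ with $\cI c\in\cO$. Unions of attainable sets are attainable. So are closures, since $\cO$ is open and $S$ is continuous.

\begin{prop}\label{P:sat}
The whole space $C(\Theta;\cC)$ is attainable.
\end{prop}

\begin{proof}
By definition $\cM_1$ is attainable. Suppose that $\cM_j$ is attainable. Let $\mathcal K$ be the set of $d\in C(\Theta;\cC)$ with the following property: whenever a coset $c'+\cM_j$ is attainable, so is $c'+d+\cM_j$. The set $\mathcal K$ is closed, and it is stable under addition.

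Every function $d$ of the form \eqref{eq:mean} belongs to $\mathcal K$. Indeed, let $c$ lie in an attainable coset, with $\cI(c+d)\in\cO$. Since $c_L\in\cM_j$, the source $c+c_L$ lies in the same coset. By Lemmas \ref{L:layer} and \ref{L:mean}, $S(\cI(c+c_L))$ is defined for large $L$ and tends to $S(\cI(c+d))$ in $C(\Theta;Z)$. So this limit is in $\mathcal G$.

By Hypothesis \ref{H1}, the convex cone generated by the values of $F_e$ is a linear subspace. Thus $-F_e(\xi)$ is a finite sum of values $F_e(\xi_i)$. Taking $B=0$ in \eqref{eq:mean} for each $\xi_i$, and using \eqref{eq:H}, we get $-r^{-\beta_2}k_e^{-1}H(A,0)\in\mathcal K$. Now replace $(A,B)$ by $(\mu A,\mu^{1-p}B)$, where $A=1$ on the support of $B_0$. It follows that
\[
r^{-\beta_2}k_e^{-1}\mu^p\big[H(A,\mu^{-p}Br^{\beta_1-\beta_j})-H(A,0)\big]\in\mathcal K .
\]
Since $r^{\beta_1-\beta_j}\le1$, as $\mu\to\infty$ this converges in $C(\Theta;\cC)$ to
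\[
r^{-\beta_{j+1}}k_e^{-1}B\,\partial_BH(1,0).
\]
The factor $B$ may have either sign. By \eqref{eq:H}, the vectors $\partial_BH(1,0)$ span $\R^N$ as $\xi$ and $m$ vary. Partitions of unity on $\Theta$ and $\Sp$, with two choices of $e$, now show that $\mathcal K$ contains $r^{-\beta_{j+1}}\cc$ for every continuous $\cc$. Hence $\cM_{j+1}$ is attainable.

It remains to note that $\bigcup_j\cM_j$ is dense. It consists of the functions $r^{-\beta_1}P(r^\gamma)$, where $P$ is a polynomial with coefficients in $C(\Theta\times\Sp;\R^N)$. Since $\gamma>0$ and $\beta_1<\beta_0$, the Weierstrass theorem shows that these approximate every element of $C(\Theta;\cC)$ which vanishes near $r=0$. Such elements are dense.
\end{proof}

\subsection{Proof of Theorem \ref{T2'}}

Put $\Phi_\theta=U_\theta-E(\chi F(U_\theta)1_D)$ on $D$. Then $\Phi\in\cO$ and $S(\Phi)=U$. Let $U^k_\theta$ be mollifications of $U_\theta$, cut off smoothly outside a neighborhood of $\overline D$. A direct computation gives
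\[
\square(1_\Gamma U^k)=1_\Gamma\square U^k+c_k\delta_\Gamma,\qquad c_k=\Big(2(\partial_t+\partial_r)+\frac{n-1}r\Big)U^k\Big|_{t=r}.
\]
Since $\beta_0>1$, we have $c_k\in C(\Theta;\cC)$. Uniformly in $\theta$, $U^k\to U$ in $L^q(D)$ and $\square U^k\to\chi F(U)$ in $L^{q'}(D)$. Therefore $\cI c_k\to\Phi$ in $C(\Theta;X)$, and Proposition \ref{P:sat} gives $U\in\mathcal G$.

So there is $\cc$ such that $S(\cI(r^{-\beta_1}\cc))$ is defined and lies at distance less than $\varrho/2$ from $U$ in $C(\Theta;Z)$. By Lemma \ref{L:data} we may take $\cc$ to be the profile of an admissible family. Lemmas \ref{L:layer} and \ref{L:data} then give solutions $U_{\ep,\theta}=S(\Lambda_\ep)$ within $\varrho$ of $U$, for all small $\ep$.

The function $\Lambda_\ep$ is supported in $\{y\ge c\delta\}$ for some $c>0$. By uniqueness on the past set $D\cap\{y<c\delta\}$, so is $U_{\ep,\theta}$. The weights are bounded below on this support, so $U_{\ep,\theta}\in L^q(D)$, continuously in $\theta$.

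For the lifespan, take $D=\Gamma_1$ and $\chi=1$, and multiply the family by a small constant $\mu>0$. The profile becomes $\mu^p\cc$, and $\mu^p\cI(r^{-\beta_1}\cc)\in\cO$ because $0\in\cO$. By Lemmas \ref{L:layer} and \ref{L:data}, the solution with data $\ep\mu(f_\theta,g_\theta)$ exists up to time $T_\ep-1$ for all small $\ep$. \qed

\section{Proof of Theorem \ref{T3} and Corollary \ref{C1}}

The blow-up solution $V$ may be unstable, so it is not enough to approximate it. We show that it is stable in finite codimension, and then use the parameter $\theta$ and Brouwer's theorem to reach its stable manifold. This scheme is familiar in blow-up theory; see \cite{BK}, and \cite{DS} for the stability of ODE blow-up for the focusing wave equation. Here it needs no information on the spectrum, and only $F\in C^1$.

\subsection{Preparation}

Consider operators $P=\square+\mathbf a^{\mu\nu}\partial_\mu\partial_\nu+\mathbf b^\mu\partial_\mu$ with small smooth coefficients, cut off outside a fixed bounded set. Let $E_P$ be the forward solution operator.

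\begin{lemma}\label{L:var}
There are $k$ and $c_1>0$ such that, if $\|(\mathbf a,\mathbf b)\|_{C^k}\le\epsilon\ll1$, then for bounded sets $B$
\[
\|E_P-E\|_{L^{q'}(B)\to L^q(B)}\lesssim\epsilon^{c_1}.
\]
\end{lemma}

\begin{proof}
With $q$ replaced by $\frac{2(n+1)}{n-1}$, the operators $E_P$ are uniformly bounded, by the local Strichartz estimate for smooth coefficients \cite{Kap,MSS}. With $q$ replaced by $2$, the identity $E_P-E=-E_P(P-\square)E$ and the energy estimates in $H^1$ and $L^2$ give the bound $O(\epsilon)$. Now interpolate.
\end{proof}

Translate $V$ so that it blows up at $t=3/4$, and regard it as a function of $(t,x)$. Set
\[
O=(\tfrac34,0),\qquad K=\{\tfrac58\le t<\tfrac34,\ |x|\le2(\tfrac34-t)\}.
\]
Let $K_j$ be the image of $K$ under the dilation by $\lambda^j$ about $O$, and let $Q=K\setminus K_1$. Define
\[
(\cS h)(\,\cdot\,)=\lambda^a\mathcal R^{-1}h\big(O+\lambda(\,\cdot-O)\big).
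\]
This is a symmetry of the equation, and $\cS V=V$. Moreover
\[
\|\cS h\|_{L^q(K)}=\lambda_0\|h\|_{L^q(K_1)},\qquad\lambda_0=\lambda^{a-\frac{n+1}q}=\lambda^{\frac{2\vartheta}{p-1}}<1 .
\]

Let $h_*=V(\frac58)+(t-\frac58)V'(\frac58)$. For $h\in L^q(K)$ and a bounded operator $\mathcal E:L^{q'}(K)\to L^q(K)$, consider the equation
\begin{equation}\label{eq:step}
U=h+\mathcal E(1_QF(U)).
\end{equation}
For $(h,\mathcal E)=(h_*,E)$, the solution equals $V$ on $Q$ and is continued as an affine function of $t$ on $K_1$. As in Lemma \ref{L:ift}, the implicit function theorem gives a solution $U$ which is a $C^1$ function of $(h,\mathcal E)$ near $(h_*,E)$. Put $\Psi(h,\mathcal E)=\cS U$. By self-similarity, $\Psi(h_*,E)=h_*$.

\begin{lemma}\label{L:stable}
There are $\mu\in(\lambda^{c_1},1)$ and a decomposition $L^q(K)=H_s\oplus H_u$, where $H_u$ is a finite dimensional space of free waves, with the following property. For small $v\in H_s$, and for sequences of operators $\mathbf e=(e_j)_{j\ge0}$ with $\|\mathbf e\|=\sup_j\mu^{-j}\|e_j\|$ small, there is $\Xi(v,\mathbf e)\in H_u$ such that the sequence
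\[
h_0=h_*+v+\Xi(v,\mathbf e),\qquad h_{j+1}=\Psi(h_j,E+e_j)
\]
is defined for all $j$ and converges to $h_*$. The map $\Xi$ is $C^1$, with $\Xi(0,0)=0$ and $D_v\Xi(0,0)=0$.
\end{lemma}

\begin{proof}
Let $\mathcal A=D_h\Psi(h_*,E)$. Then
\[
\mathcal A-\cS=\cS E1_QDF(V)\big(I-E1_QDF(V)\big)^{-1}.
\]
This operator is compact by \eqref{eq:local}. So the spectrum of $\mathcal A$ in $\{|z|>\lambda_0\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\mu\in(\max(\lambda_0,\lambda^{c_1}),1)$ with no spectrum on $|z|=\mu$. Let $H_s$ and $H_u$ be the spectral subspaces for the inside and the outside of this circle, with projections $\Pi_s$ and $\Pi_u$.

Let $H_0\subset L^q(K)$ be the closed subspace of free waves. It is preserved by $\cS$ and contains the range of $\mathcal A-\cS$. Hence $\operatorname{dist}(\mathcal A^jh,H_0)\le\lambda_0^j\|h\|$. Each $h\in H_u$ equals $\mathcal A^jh'$ with $\|h'\|\lesssim\mu^{-j}\|h\|$. Letting $j\to\infty$ gives $H_u\subset H_0$.

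We now follow Irwin \cite{Irwin}. In the space of sequences $(v_j)$ with norm $\sup\mu^{-j}\|v_j\|$, consider the equations
\[
v_{j+1}=\Psi(h_*+v_j,E+e_j)-h_*,\qquad\Pi_sv_0=v .
\]
They are given by a $C^1$ map. Indeed, $D\Psi$ is continuous, and each sequence together with its limit $0$ is a compact set. The linearization at zero is $(v_j)\mapsto((v_{j+1}-\mathcal Av_j)_j,\Pi_sv_0)$. It is invertible: one solves forward in $H_s$, and backward from infinity in $H_u$. The implicit function theorem gives the solution, and we set $\Xi=\Pi_uv_0$. The linearized solution for $\mathbf e=0$ is $v_j=\mathcal A^jv\in H_s$, so $D_v\Xi(0,0)=0$.
\end{proof}

We apply the lemma as follows. Let $P$ be as in Lemma \ref{L:var}, with $\mathbf a(O)=0$. Let $P_j$ be the operator with coefficients $\mathbf a(O+\lambda^j(\cdot-O))$ and $\lambda^j\mathbf b(O+\lambda^j(\cdot-O))$. Their $C^k$ norms near $K$ are $O(\epsilon\lambda^j)$. So $e_j=E_{P_j}-E$ satisfies $\|\mathbf e\|\lesssim\epsilon^{c_1}$. We claim that, if $h_0$ is as in Lemma \ref{L:stable}, then
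\begin{equation}\label{eq:nosol}
u=h_0+E_P(1_KF(u))\quad\text{has no solution in }L^q(K).
\end{equation}
Suppose that $u$ is a solution. By causality, uniqueness and induction, $\cS^ju=h_j+E_{P_j}(1_KF(\cS^ju))$, and $\cS^ju$ agrees on $Q$ with the solution of \eqref{eq:step} for $(h_j,E_{P_j})$. Thus $\cS^ju\to V\ne0$ in $L^q(Q)$. This contradicts $\|\cS^ju\|_{L^q(K)}\le\lambda_0^j\|u\|_{L^q(K)}$, and proves the claim.

\subsection{Proof of Theorem \ref{T3}(i)}

Take
\[
D=\{r<t<1-r\},\qquad\chi=1_{\{t<5/8\}} .
\]
Then $\overline K\subset D$, and $\tau\ge1/2$ at the points of $D$ where $\chi\neq1$.

Free waves with $C_c^\infty$ data at $t=5/8$ are dense in $H_0$. This follows by dilating about an interior point of the convex set $K$, mollifying, and cutting off the data outside the base of $K$. Since $H_u\subset H_0$, there is a linear map $\theta\mapsto h_\theta$ from $H_u$ to such waves, with $\Pi_uh_\theta=\theta$. Let $\Theta$ be the closed ball of radius $\rho$ in $H_u$.

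For $t\ge5/8$ put $U_\theta=h_*+h_\theta$. For $-1<t<5/8$, let $U_\theta$ solve $\square U=F(U)$ backward with the same Cauchy data at $t=5/8$. This is a compactly supported perturbation of the bounded solution $V$. By the unweighted, time reversed form of Lemma \ref{L:ift}, it exists for small $\rho$ and is continuous in $\theta$. Then $\square U_\theta=\chi F(U_\theta)$ near $\overline D$.

Let $\varrho_1>0$. Theorem \ref{T2'} gives data $(f_\theta,g_\theta)$ such that, for all small $\ep$,
\begin{equation}\label{eq:err}
U_{\ep,\theta}|_K=h_*+h_\theta+E_1(\theta),\qquad\|E_1(\theta)\|_{L^q(K)}\le\varrho_1,
\end{equation}
with an error $E_1(\theta)$ which is continuous in $\theta$. The function \eqref{eq:err} has the form $h_0$ of Lemma \ref{L:stable} exactly when
\begin{equation}\label{eq:fix}
\theta=\Xi\big(\Pi_s(h_\theta+E_1(\theta)),\mathbf e\big)-\Pi_uE_1(\theta).
\end{equation}
The right side has norm $o(\rho)+O(\varrho_1+\|\mathbf e\|)$. Fix $\rho$ small, and then $\varrho_1\ll\rho$. Whenever $\|\mathbf e\|\ll\rho$, Brouwer's theorem gives a solution $\theta\in\Theta$ of \eqref{eq:fix}.

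Take $\mathbf e=0$ and this $\theta$. Suppose that the solution of \eqref{eq:main} with data $\ep(f_\theta,g_\theta)$ exists up to time $\frac34T_\ep-1$. By uniqueness, its rescaling $u$ equals $U_{\ep,\theta}$ on $D\cap\{t<5/8\}$. So $u=U_{\ep,\theta}+E(1_KF(u))$ on $K$, which contradicts \eqref{eq:nosol}. Hence $T_*\le T_\ep$. The lower bound is part of Theorem \ref{T2'}. \qed

\subsection{Proof of Theorem \ref{T3}(ii)}

Keep the family above, fix a small $\ep$, and let $t^*=\frac34T_\ep-1$. For large $|x_0|$, the intermediate value theorem gives $s$ near $t^*$ with $s\,(-\g^{00}(s,x_0))^{-1/2}=t^*$. Choose affine coordinates $(t',x')$ with $t'=(-\g^{00}(s,x_0))^{-1/2}t$, in which the point $(s,x_0)$ is $(t^*,0)$ and $\g=\m$ at that point. Their linear part can be taken to tend to the identity as $|x_0|\to\infty$.

On the initial surface $t'=0$ we prescribe $(u,\partial_{t'}u)=\ep(f_\theta,g_\theta)(x')$. For large $|x_0|$, these data have the required support and size in the original coordinates.

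Rescale $(t',x')$ as in Theorem \ref{T2}. Then $\square_\g$ becomes an operator $P$ with $\mathbf a(O)=0$. By Hypothesis \ref{H3}, its coefficients $\mathbf a,\mathbf b$ tend to zero in $C^k$ on bounded sets as $|x_0|\to\infty$. Let
\[
B=\{\delta<t<\tfrac34,\ t+\tfrac{20}{21}r<\tfrac9{10}\},\qquad\delta=1/T_\ep .
\]
Then $K\subset B$ and $B\cap\Gamma\subset D$. For large $|x_0|$, the set $B$ contains the causal past in $\{t>\delta\}$ of each of its points, both for $\square$ and for $P$.

Extended by zero, $U_{\ep,\theta}$ solves \eqref{eq:rescaled} in $L^q(B)$. Let $\Lambda^P_\ep$ be the solution of $P\Lambda=0$ with the same Cauchy data as $\Lambda_\ep$ at $t=\delta$. As $|x_0|\to\infty$, energy estimates give $\Lambda^P_\ep\to\Lambda_\ep$ in $L^q(B)$, uniformly in $\theta$, and Lemma \ref{L:var} gives $E_P\to E$. By the implicit function theorem and the compactness of $\Theta$, the equation
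\[
U=\Lambda^P_\ep+E_P(\chi F(U))
\]
has a solution for large $|x_0|$. It is continuous in $\theta$ and satisfies \eqref{eq:err} with $2\varrho_1$ in place of $\varrho_1$. Also $\|\mathbf e\|\to0$ for $e_j=E_{P_j}-E$. So \eqref{eq:fix} has a solution $\theta$. As before, \eqref{eq:nosol} excludes a solution in $L^q(B)$ with these data. In the original coordinates, $B$ is a bounded subset of $\{0\le t<T_\ep,\ |x|>R_0\}$. This proves (ii). \qed

\subsection{Proof of Corollary \ref{C1}}

The nonlinearities are odd and their values span, so only Hypothesis \ref{H2} has to be checked.

For the complex equation, $V=c(-t)^{-a+i\beta}$ with $c>0$ is a solution if
\[
(a-i\beta)(a+1-i\beta)=\kappa c^{p-1}.
\]
As $\beta$ runs over $\R$, the argument of the left side takes every value in $(-\pi,\pi)$. So a solution exists, and $\mathcal R$ is multiplication by $\lambda^{i\beta}$. For the system with $\kappa_1=\kappa_2$, take $u=c(-t)^{-a}$ and $v=\kappa_1u$, with $c^{p-1}=a(a+1)$.

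By symmetry, it remains to treat
\[
u''=|v|^{p-1}v,\qquad v''=-|u|^{p-1}u .
\]
We use a fixed point argument, as in Astashova's work on Emden--Fowler equations \cite{Ast}. The quantity $\mathcal Q=u'v-uv'$ satisfies $\mathcal Q'=|u|^{p+1}+|v|^{p+1}$. Consider initial values in
\[
\Sigma=\{u\ge0,\ u'\ge0,\ v=0,\ v'\le0\}\setminus\{0\}.
\]
Then $\mathcal Q(0)\ge0$, and $v<0$ for small $t>0$. As long as $v<0$, the function $u$ is strictly concave.

The function $v$ returns to zero. Suppose instead that $v<0$ on the whole maximal interval. If $u\ge0$ throughout, then $u$ is bounded on bounded intervals, so the solution is global. In this case $v$ is concave, so $u''\le-c<0$ for large $t$, a contradiction. Otherwise $u\le-c$ from some time on. Then $v$ is convex and negative, hence bounded on bounded intervals, and the solution is global. But $v''\ge c^p$ contradicts $v<0$.

Let $s>0$ be the first zero of $v$. If $u(s)\ge0$, then $u\ge0$ on $[0,s]$ and $v$ is nonincreasing there, which is impossible. So $u(s)<0$, and $u'(s)<0$ by concavity. Also $v'(s)>0$, since $\mathcal Q(s)>0$. Thus the state at time $s$ lies in $-\Sigma$, and the zero of $v$ is transversal.

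The time $s$ is locally bounded below on $\Sigma$, because one of $u,u',-v'$ is initially positive while all three are negative at time $s$. So $s$ is continuous on $\Sigma$. Sending the initial state to minus the state at time $s$ defines a continuous map $\Sigma\to\Sigma$, which commutes with the scaling. The quotient of $\Sigma$ by the scaling is a closed triangle. By Brouwer's theorem, some solution $V=(u,v)$ satisfies
\[
V(s+t)=-\mu^aV(\mu t)\quad\text{for some }\mu>0 .
\]
Since $\mu^{2a+1}\mathcal Q(0)=\mathcal Q(s)>\mathcal Q(0)\ge0$, we have $\mu>1$. The relation extends $V$ to all $t<s/(1-\mu^{-1})$. After a time translation, Hypothesis \ref{H2} holds with $\lambda=1/\mu$ and $\mathcal R=-I$. \qed

\end{document}
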